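# Rational curves tangent to distributions, and orbifold uniruledness, on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ou proved that a compact Kähler manifold $X$ is uniruled if and only if $K_X$ is not pseudoeffective. We show that if $V\subset T_X$ is any saturated subsheaf, integrable or not, and $K_V$ is not pseudoeffective, then $X$ is covered by rational curves *tangent to $V$*. These curves satisfy a degree bound that is optimal for foliations of every rank. We also extend Ou's equivalence to logarithmic and orbifold pairs, which proves Campana's uniruledness conjecture for smooth compact Kähler orbifold pairs. Both results follow from a single theorem.

## 1. Introduction

Throughout, $X$ is a connected compact Kähler manifold of dimension $n$, and "psef" means pseudoeffective. Divisors, line bundles and closed forms are identified with their cohomology classes. For $f:\mathbb P^1\to X$ we write $\beta\cdot f=\int f^*\beta$. We put $dd^c=\frac i\pi\partial\bar\partial$.

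### 1.1. The best known results

Ou [Ou, Theorem 1.1] proved that $X$ is uniruled if and only if $K_X$ is not psef. The projective case is due to Miyaoka–Mori [MM] and Boucksom–Demailly–Păun–Peternell [BDPP]. The following refinements are known.

* **Degrees.** If $\omega$ is Kähler and $K_X+\omega$ is not psef, then every point lies on a rational curve $R$ with $\omega\cdot R\le n+1$. This is due to Li–Sun–Wang–Zhou [LSWZ, Theorem 1.3], and to Jovinelly–Lehmann–Riedl [JLR] in the projective case. The theorem in [LSWZ] allows singularities and a boundary, but it does not control how $R$ meets the boundary.
* **Foliations.** A foliation of positive minimal slope has rationally connected general leaf closures [Ou, Theorem 1.4], [CP, Corollary 1.5]. This extends [BM] and [CaP]. For foliations of rank $r$ on *projective* varieties, bend-and-break holds with the optimal constant $r+1$; see [L+, §3.1].
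* **Pairs.** For *projective* $X$, Chen–Tseng [CT1] proved the logarithmic bend-and-break conjecture of Keel–McKernan. They also proved orbifold uniruledness when $-(K_X+\Delta)$ is big, and orbifold rational connectedness when it is nef and big [CT2]. Campana conjectured that orbifold uniruledness is equivalent to $K_X+\Delta$ not being psef; see [Ca] and [CT1, §1.3].

The nonvanishing problem, which replaces pseudoeffectivity by the existence of pluricanonical sections, is a separate question and is not considered here.

### 1.2. New results

A *distribution* is a saturated coherent subsheaf $V\subset T_X$ of rank $r\ge1$. **It need not be closed under the Lie bracket.** Put $K_V=(\det V)^*$, and let $X_V$ be the open set where $V$ is a subbundle. A nonconstant map $f:\mathbb P^1\to X$ is *tangent to $V$* if it meets $X_V$ and its derivative lies in $V$ there.

Let $s(V)$ be the generic rank of the sheaf of Lie algebras generated by $V$. Then $r\le s(V)\le n$, and $s(V)=r$ for a foliation.

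**Theorem A.** *Let $V$ be a distribution and $\beta$ a nef class. If $K_V+\beta$ is not psef, then every point of $X_V$ lies on a rational curve $R$ tangent to $V$ with*
$$\beta\cdot R<s(V)+1.$$

For foliations the constant is optimal in every rank. To see this, take the foliation by the $\mathbb P^r$-factors of $\mathbb P^r\times Y$, and $\beta=cH$ with $c\nearrow r+1$.

An *orbifold divisor* is a sum $\Delta=\sum_{i=1}^b(1-\frac1{m_i})D_i$, where the $D_i$ are distinct prime divisors and $m_i\in\{2,3,\dots,\infty\}$. Put $D=\sum D_i$.

A *$\Delta$-line* is a nonconstant map $f:\mathbb P^1\to X$, with image not in $D$, such that $\operatorname{ord}_zf^*D_i$ is divisible by $m_i$ for all $i$ and all $z\in\mathbb C=\mathbb P^1\setminus\{\infty\}$. For $m_i=\infty$ this means that the order is zero.

A *family* of maps is a holomorphic map $\Phi:M\times\mathbb P^1\to X$, where $M$ is a connected manifold and the maps $f_u=\Phi(u,\cdot)$ are pairwise distinct. Its dimension is $\dim M$. It is *dominating* if $u\mapsto f_u(0)$ is a submersion at some point.

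**Theorem B.** *Suppose that $D$ has simple normal crossings.*

1. *$K_X+\Delta$ is not psef if and only if a $\Delta$-line passes through a general point of $X$.*
2. *For a nef class $\beta$, the class $K_X+\Delta+\beta$ is not psef if and only if there is a dominating family of $\Delta$-lines $f$ with $(K_X+\Delta+\beta)\cdot f<0$.*

For $\Delta=0$, part 1 is Ou's theorem. For $\Delta=D$, it characterizes when $X\setminus D$ is generically covered by images of the affine line. If all $m_i$ are finite, with least common multiple $m$, then $f(z^m)$ satisfies the divisibility conditions on all of $\mathbb P^1$. So part 1 proves Campana's conjecture, with divisible orbifold rational curves.

Both theorems follow from the next one. Let $\Delta_V$ be the part of $\Delta$ supported on those $D_i$ to which $V$ is *not* generically tangent.

**Theorem C.** *Let $V$ be a distribution, $\Delta$ an orbifold divisor with arbitrary support, and $\beta$ a nef class. Suppose that $K_V+\Delta_V+\beta$ is not psef. Then, for arbitrarily large $p$, there is a family of $\Delta$-lines tangent to $V$, of dimension $n+p$, with*
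$$\beta\cdot f<p.$$
*The points $f(0)$ cover a dense Zariski open subset of $X$.*

We also obtain generic semipositivity for distributions. The case $V=T_X$ is [CP, Theorem 1.4].

**Corollary D.** *If some point of $X_V$ lies on no rational curve tangent to $V$, then every torsion-free quotient of every tensor power of $V^*$ has psef determinant.*

**Comparison with earlier work.** Theorem A for $V=T_X$ is the bound of [LSWZ]. To my knowledge:

* for non-integrable $V$, Theorems A and C are new even when $X$ is projective and $\beta=0$;
* for foliations $V\ne T_X$, the sharp bound is new in the Kähler case;
* for $\Delta\neq0$, Theorem B is new in the Kähler case. Its projective case overlaps with [CT1, CT2].

I do not claim a degree bound for $\Delta$-lines, and I do not know whether $s(V)$ can always be replaced by $r$.

**Method and credit.** The idea that a sufficiently positive weighted jet is the jet of a polynomial map is due to Dong–Gao–Guo–Sun–Wu–Xie [D+]. Boundary line bundles are trivialized along jets in [CT1]. Those papers work over a negative curve in a projective variety. We work over all of $X$ and use a Kähler analogue of S. Zhang's inequality of successive minima [Zh], which also yields the dimension estimate in Theorem C. The harmonic sum in Lemma 3.1 goes back to Green–Griffiths [GG], and Section 7 adapts the simultaneous breaking of [JLR].

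## 2. Reduction to a projective fibration

A class $\alpha\in H^{n-1,n-1}(X,\mathbb R)$ is *movable* if it is nonnegative on psef classes. Slopes are defined by $\mu_\alpha(\mathcal E)=c_1(\mathcal E)\cdot\alpha/\operatorname{rk}\mathcal E$. Apart from classical results, we use only the following two facts.

**(F1)** [Ou, Lemmas 4.3 and 4.4] Harder–Narasimhan filtrations exist for every movable class $\alpha$. The maximal slope, and hence by duality the minimal slope, is additive under reflexive tensor products.

**(F2)** [Ou, Theorem 1.4], [CP, Corollary 1.5] A foliation $\mathcal F$ with $\mu_{\alpha,\min}(\mathcal F)>0$ for some movable $\alpha$ is induced by a meromorphic fibration with rationally connected general fibres.

**Lemma 2.1.** *Under the hypotheses of Theorem C, there exist a modification $\mu:X'\to X$, a projective surjection $g:X'\to S$ with connected fibres between compact Kähler manifolds, a distribution $V'$ on $X'$, and an orbifold divisor $\Delta'$ with simple normal crossing support, such that:*

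1. *$dg(V')=0$, and generically $d\mu(V')\subset V$;*
2. *$K_{V'}+\Delta'_{V'}+\mu^*\beta$ is not psef;*
3. *for every $\Delta'$-line $f$, the set $f(\mathbb C)$ avoids $\operatorname{Exc}(\mu)$, and $\mu\circ f$ is a $\Delta$-line.*

*Proof.* If $n=1$, take $X'=X$ and let $S$ be a point. Assume $n\ge2$. Since the psef cone is closed and convex, there is a movable $\alpha$ with $(K_V+\Delta_V+\beta)\cdot\alpha<0$. In particular $c_1(V)\cdot\alpha>0$.

Let $\mathcal F\ne0$ be the part of the Harder–Narasimhan filtration of $T_X$ with positive slopes. Every subsheaf of $T_X/\mathcal F$ has degree at most $0$. By (F1), the bracket map $\mathcal F\otimes\mathcal F\to T_X/\mathcal F$ vanishes, so $\mathcal F$ is a foliation.

The sheaf $W=V\cap\mathcal F$ is saturated, and $V/W$ embeds in $T_X/\mathcal F$. Hence $c_1(W)\cdot\alpha\ge c_1(V)\cdot\alpha>0$, so $W\neq0$. Also $\Delta_W\le\Delta_V$. Therefore $K_W+\Delta_W+\beta$ is negative on $\alpha$ and is not psef.

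By (F2) and resolution of singularities, there is a sequence of blow-ups $\mu:X'\to X$ on which $\mathcal F$ is induced by a fibration $g:X'\to S$ with rationally connected general fibres. We may take $S$ to be a Kähler manifold [Va], and $\mu^{-1}(D)\cup\operatorname{Exc}(\mu)$ to have simple normal crossings.

Let $V'$ be the distribution induced by $W$. Let $\Delta'$ be the strict transform of $\Delta$ plus all exceptional divisors with coefficient $1$. Properties 1 and 3 are clear. Property 2 holds because the class in question pushes forward to $K_W+\Delta_W+\beta$.

It remains to show that $g$ is projective. This is known (cf. [CH]), and we recall the argument. The general fibre has no holomorphic forms of positive degree, so every holomorphic $2$-form on $X'$ comes from $S$. By density of rational classes, there is a rational class
$$u=\omega'+g^*(\tau+\bar\tau)$$
with $\omega'$ Kähler and $\tau\in H^{2,0}(S)$. Let $e$ be the fibre dimension and put $c=(e+1)g_*(u^e)\in\mathbb Q_{>0}$. The projection formula gives
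$$u-c^{-1}g^*g_*(u^{e+1})=\omega'-c^{-1}g^*g_*(\omega'^{\,e+1}).$$
The left side is rational. The right side has type $(1,1)$ and is relatively Kähler. So a multiple of this class is the class of a $g$-ample line bundle. ∎

It therefore suffices to prove Theorem C on $X'$. The resulting family descends to $X$ after we discard the maps with $\mu f(0)\notin X_V$. Since being non-psef is an open condition, in Sections 3–6 we may assume the following.

> **(∗)** $g:X\to S$ is projective and surjective with connected fibres, $S$ is a compact Kähler manifold, $dg(V)=0$, and $D$ has simple normal crossings. There are a Kähler form $\omega$ and a number $t>1$ such that $\omega-\beta$ is a Kähler class and $K_V+\Delta_V+t\omega$ is not psef.

We will also use the following description of tangency. The inclusion $V\subset T_X$ defines a section $\vartheta$ of $\bigwedge^rT_X\otimes K_V$. Put $E=\bigwedge^{r+1}T_X\otimes K_V$. A nonconstant map $f$ that meets $X_V$ is tangent to $V$ exactly when
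$$df\wedge\vartheta=0\quad\text{in }H^0(\mathbb P^1,K_{\mathbb P^1}\otimes f^*E).\tag{2.1}$$

## 3. Framed jets

Fix a line bundle $A_0$ such that $A_0$ and all $A_i=A_0\otimes\mathcal O(D_i)$ are $g$-very ample. For $k\geq1$ put $\mathcal O_k=\mathbb C[z]/(z^{k+1})$.

A *framed $k$-jet* at $x\in X$ is a map $\gamma:\operatorname{Spec}\mathcal O_k\to X$ with $\gamma(0)=x$, together with isomorphisms
$$e_i:\gamma^*A_i\longrightarrow (A_i)_x\otimes\mathcal O_k\qquad(0\le i\le b)$$
that are the identity at $z=0$. Here $(A_i)_x$ is the fibre at $x$. The group $\mathbb C^*$ acts by rescaling $z$.

We use these jets over $X\setminus D$, and extend the space across $D$ as follows.

**Charts.** Take local coordinates $x_l$ adapted to $D$. Put $x_l=y_l^m$ if $\{x_l=0\}$ is a component of finite multiplicity $m$, and $x_l=y_l$ otherwise. The $y$-charts define an orbifold $\mathcal X$ with underlying space $X$.

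Call $l$ *logarithmic* if $\{x_l=0\}$ has multiplicity $\infty$. Put $\eta_l=dy_l/y_l$ for logarithmic $l$, and $\eta_l=dy_l$ otherwise. Let $T$ be the vector bundle on $\mathcal X$ whose dual has local frame $(\eta_l)$.

Choose local frames $a_i$ of $A_i$. We introduce coordinates $y_{l,j}$ and $w_{i,j}$ of weight $j$, for $1\le j\le k$, by writing
$$y_l(z)=\begin{cases}y_l\exp\big(\sum_jy_{l,j}z^j\big)&l\text{ logarithmic},\\ y_l+\sum_jy_{l,j}z^j&\text{otherwise},\end{cases}\qquad e_i(\gamma^*a_i)=\exp\Big(\sum_jw_{i,j}z^j\Big)a_i(x).$$

For a holomorphic function $\varphi$, the $z^j$-coefficient of $\varphi(y(z))$ is a polynomial of weight $j$ in these coordinates, with holomorphic coefficients. A change of chart multiplies logarithmic coordinates and frames by units. Hence the transition maps are holomorphic across $D$ and weighted homogeneous.

We obtain an orbifold bundle $J\to\mathcal X$ with fibre $\mathbb C^{(n+b+1)k}$. Over $X\setminus D$ it is the manifold of framed jets.

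Let $\mathcal Q=(J\setminus0)/\mathbb C^*$. As a complex space, $\mathcal Q$ is the relative Proj of the graded algebra of fibrewise polynomial functions on $J$. It is therefore projective over $X$. We write $\pi$ for all projections to $X$, and $\xi$ for the class of the $\pi$-ample $\mathbb Q$-line bundle $\mathcal O(1)$.

A smooth metric on a power of $\mathcal O(1)$ gives a function $\|\cdot\|$ on $J\setminus0$ with $\|\zeta\gamma\|=|\zeta|\,\|\gamma\|$ for $\zeta\in\mathbb C^*$. The form $dd^c\log\|\cdot\|$ represents $\xi$, and the set $\{\|\gamma\|=1\}$ is compact.

**Jets tangent to $V$.** Let $\widetilde V\subset T$ be the saturated subsheaf that equals $V$ away from $D$. It is a subbundle over an open set $X^\circ$ whose complement is analytic of codimension at least $2$. Define an analytic subset $J_V\subset J$ by
$$\gamma^*\eta\equiv0\pmod{z^k\,dz}\quad\text{for all local sections }\eta\text{ of }T^*\text{ annihilating }\widetilde V.$$

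Over $X^\circ$, after renumbering, the annihilator is locally generated by forms $\eta_l-\sum_{c\le r}h_{lc}\eta_c$ with $l>r$. Since $\gamma^*\eta_l=\sum_j jy_{l,j}z^{j-1}dz$, the equations become
$$y_{l,j}=\sum_{c\le r}h_{lc}\,y_{c,j}+(\text{a polynomial in coordinates of weight}<j).$$
They are solved recursively, and this does not require integrability.

Thus $J_V$ is a bundle over $X^\circ$ with $\rho=r+b+1$ free coordinates of each weight $1,\dots,k$. Modulo coordinates of lower weight, those of weight $j$ transform as coordinates on a vector bundle $\widehat V$. This bundle is an extension of $\widetilde V$ by $\mathcal O^{b+1}$.

Let $\mathcal P^\circ\subset\mathcal Q$ be the projectivization of $J_V|_{X^\circ}$, and let $\mathcal P$ be its closure. Then $\mathcal P$ is an irreducible component of $(J_V\setminus0)/\mathbb C^*$. It has dimension $n+N-1$, where $N=\rho k$. Since $dg(V)=0$, the jet $g\circ\gamma$ is constant for every $\gamma$ lying over $\mathcal P$.

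**Lemma 3.1.** *Let $H_k=\sum_{j=1}^k1/j$. For $\pi:\mathcal P\to X$, the number $v=\pi_*(\xi^{N-1})$ is positive, and*
$$\pi_*(\xi^N)=vH_k\,(K_V+\Delta_V).$$

*Proof.* We have $v>0$ because $\xi$ is $\pi$-ample.

We first check that $c_1(\widetilde V)=-(K_V+\Delta_V)$. Work at a general point of $D_i=\{x_1=0\}$.

If $V$ is tangent to $D_i$, then a frame of $V$ lifts to a frame of $\widetilde V$. Otherwise choose a frame $v_1,\dots,v_r$ with $v_1(x_1)=1$ and $v_c(x_1)=0$ for $c>1$. A frame of $\widetilde V$ is then obtained by replacing $v_1$ with $y_1^{m_i-1}v_1$, or with $x_1v_1$ if $m_i=\infty$. In both cases the determinant changes by $-(1-1/m_i)D_i$, as required.

Let $\mathcal P_j\subset\mathcal P^\circ$ be the suborbifold where all coordinates of weight $<j$ vanish. On $\mathcal P_j$, the coordinates of weight $j$ form a section of $\pi^*\widehat V\otimes\mathcal O(j)$. This section is transverse to zero, and its zero set is $\mathcal P_{j+1}$. Since $\mathcal P_1=\mathcal P^\circ$ and $\mathcal P_{k+1}=\emptyset$, we get
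$$\prod_{j=1}^kc_\rho\big(\pi^*\widehat V\otimes\mathcal O(j)\big)=0\quad\text{in }H^*(\mathcal P^\circ,\mathbb R).$$
After division by $(k!)^\rho$ this reads
$$\xi^N+H_k\,\pi^*c_1(\widehat V)\,\xi^{N-1}+\dots=0.$$
The omitted terms are pullbacks multiplied by powers $\xi^j$ with $j\le N-2$, so their push-forwards vanish.

Pushing forward gives the formula on $X^\circ$. It holds on $X$ because the restriction $H^2(X,\mathbb R)\to H^2(X^\circ,\mathbb R)$ is injective. ∎

## 4. An inequality of successive minima

Call an irreducible closed analytic set $Z\subset\mathcal P$ *dominant* if $\pi(Z)=X$, and put
$$p(Z)=\dim Z-n+1.$$
A class is *psef on $Z$* if its pullback to a desingularization of $Z$ is psef.

**Lemma 4.1.** *Let $\lambda_1,\dots,\lambda_N$ be real numbers, and put $\theta_i=\xi+\lambda_i\pi^*\omega$. Suppose that each $\theta_i$ is psef on every dominant $Z$ with $p(Z)\ge i$. Then*
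$$H_k(K_V+\Delta_V)+(\lambda_1+\dots+\lambda_N)\,\omega$$
*is psef.*

*Proof.* We prove the following claim by induction on $a\in\{0,\dots,N\}$.

> Let $Y$ be a connected compact Kähler manifold, let $\nu:Y\to\mathcal P$ be holomorphic, and put $h=\pi\nu$. Let $\beta_1,\dots,\beta_c$ be nef classes on $Y$, where $a+c=\dim Y-n+1$. Then
> $$\Gamma=h_*\big(\nu^*(\theta_1\cdots\theta_a)\,\beta_1\cdots\beta_c\big)$$
> is psef.

For $a=0$, the class $\Gamma$ is a limit of push-forwards of products of Kähler forms, so it is psef. Now let $a\ge1$ and put $Z=\nu(Y)$.

*Case 1: $Z$ is not dominant.* Adding a multiple of $\pi^*\omega$ to one $\theta_i$ changes $\Gamma$ by a multiple of $\omega$. The coefficient is an integral over a general fibre of $h$, and that fibre is empty. So $\Gamma$ does not change. Since $\xi$ is $\pi$-ample, we can make all $\nu^*\theta_i$ nef in this way, and then apply the case $a=0$.

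*Case 2: $Z$ is dominant and $p(Z)<a$.* Let $\chi$ be an $(n-1,n-1)$-form on $X$. The form $\pi^*\chi\wedge\theta_1\wedge\dots\wedge\theta_a$ has bidegree $(n-1+a,n-1+a)$, and $n-1+a>\dim Z$. Its pullback to $Y$ therefore vanishes. Hence $\Gamma=0$.

*Case 3: $Z$ is dominant and $p(Z)\ge a$.* Then $\nu^*\theta_a$ is psef. For any Kähler class $\kappa$ on $Y$, the class $\nu^*\theta_a+\kappa$ is big. By Demailly's regularization [De] and resolution of singularities, there is a Kähler modification $\mu:Y'\to Y$ with
$$\mu^*(\nu^*\theta_a+\kappa)=\beta'+\sum_lc_lE_l.$$
Here $\beta'$ is nef, $c_l\ge0$, and the $E_l$ are smooth prime divisors.

Apply the claim for $a-1$ to $Y'$, with the additional nef class $\beta'$, and also to each $E_l$. Summing shows that $\Gamma$ becomes psef when $\nu^*\theta_a$ is replaced by $\nu^*\theta_a+\kappa$. Letting $\kappa\to0$ proves the claim.

Finally, take $a=N$, $c=0$, and let $Y$ be a Kähler desingularization of $\mathcal P$. Then
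$$\Gamma=\pi_*(\xi^N)+v\Big(\sum_i\lambda_i\Big)\omega,$$
and Lemma 3.1 finishes the proof. ∎

## 5. From jets to rational curves

For a dominant $Z$, let $\widehat Z\subset J\setminus0$ be the cone over $Z$. It is irreducible, of dimension $n+p(Z)$.

**Lemma 5.1.** *Let $M$ be a smooth, dense, $\mathbb C^*$-invariant Zariski open subset of $\widehat Z$. Let $\Psi\not\equiv-\infty$ be a quasi-psh function on $M$ such that*
$$\Psi(\zeta\gamma)=\Psi(\gamma)+a\log|\zeta|,\qquad dd^c\Psi\ge-c\,\pi^*\omega,\qquad\sup_{\|\gamma\|=1}\Psi<\infty.$$
*Then $a\xi+c\pi^*\omega$ is psef on $Z$.*

*Proof.* The function $\Psi-a\log\|\cdot\|$ descends to a dense Zariski open subset of a desingularization of $Z$. There it is $(a\xi+c\pi^*\omega)$-psh and bounded above. Hence it extends across the complement. ∎

**Proposition 5.2.** *There is a constant $C_1>0$, independent of $k$, with the following property. Let $Z$ be dominant, let $\lambda\ge C_1/k$, and suppose that $\xi+\lambda\pi^*\omega$ is not psef on $Z$. Then there is a family of $\Delta$-lines tangent to $V$, of dimension $n+p(Z)$, with*
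$$\omega\cdot f<1/\lambda.$$
*The points $f(0)$ cover a dense Zariski open subset of $X$.*

*Proof.* Note that $\xi$ itself is not psef on $Z$. Fix smooth metrics on the bundles $A_i$.

**Step 1: the high Taylor coefficients vanish.** For a local section $\tau$ of $g_*A_i$, write
$$e_i(\gamma^*\tau)=\sum_{j=0}^k\tau_j(\gamma)z^j.$$
Each $\tau_j$ is a holomorphic section of $\pi^*A_i$ of weight $j$. Since $g\circ\gamma$ is constant on $\widehat Z$, the map $\tau\mapsto\tau_j|_{\widehat Z}$ is $\mathcal O_S$-linear.

Choose a finite open cover of $S$ by sets $U$ such that each $g_*A_i$ has generators $\tau^{U,0},\dots,\tau^{U,L}$ near $\overline U$. For fixed $i$ and $j$, put
$$\psi_U=\tfrac12\log\sum_l|\tau^{U,l}_j|^2.$$
Then $dd^c\psi_U$ is bounded below by minus the curvature form of $A_i$. By $\mathcal O_S$-linearity, $\psi_U\le\psi_{U'}+B$ on overlaps, with $B$ independent of $j$, $k$ and $Z$.

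Choose smooth functions $\chi_U$ on $S$ that equal $0$ on a shrinking of the cover and equal $-B-1$ near $S\setminus U$. Put
$$\Psi=\max_U\big(\psi_U+\chi_U\circ g\circ\pi\big).$$
Near the boundary of $U$, the term indexed by $U$ is dominated by another term. Hence $dd^c\Psi\ge-C_0\pi^*\omega$, with $C_0>0$ independent of $j$, $k$ and $Z$. By Lemma 5.1, if some $\tau_j$ is not identically zero on $\widehat Z$, then $j\xi+C_0\pi^*\omega$ is psef on $Z$.

Next let $\sigma_i$ be the canonical section of $\mathcal O(D_i)=A_i\otimes A_0^{-1}$. For $\gamma$ over $x\notin D$, write
$$(e_i\otimes e_0^{-1})(\gamma^*\sigma_i)=\sigma_i(x)\,q_i(z),\qquad q_i(0)=1.$$
Define functions $c_{i,j}$ by
$$1+\sum_{j=1}^kc_{i,j}z^j\equiv\begin{cases}q_i^{1/m_i}&m_i<\infty,\\ q_i&m_i=\infty.\end{cases}$$

In a chart with $D_i=\{x_l=0\}$, the right side equals $y_l(z)/y_l$ times a series with holomorphic coefficients. So $y_lc_{i,j}$ is holomorphic on that chart of $J$ if $m_i<\infty$, and $c_{i,j}$ is holomorphic there if $m_i=\infty$.

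If $c_{i,j}\not\equiv0$ on $\widehat Z$, then Lemma 5.1 applies to
$$\log|c_{i,j}|+\tfrac1{m_i}\log|\sigma_i|.$$
After enlarging $C_0$, it shows that $j\xi+C_0\pi^*\omega$ is psef on $Z$. When $m_i=\infty$, it shows that $j\xi$ is psef on $Z$.

Put $d=\lfloor C_0/\lambda\rfloor$. For $j>d$ we have $C_0/j<\lambda$. Therefore, on $\widehat Z$,
$$\tau_j=0\ \text{ and }\ c_{i,j}=0\quad(d<j\le k),\qquad\qquad q_i=1\quad\text{if }m_i=\infty.\tag{5.1}$$

We have $k\ge(C_1/C_0)\,d$. Below we need finitely many inequalities $k\ge Cd$, with constants $C$ independent of $k$ and $Z$. We choose $C_1$ so large that they all hold.

**Step 2: the jets come from rational curves tangent to $V$.** Let $\gamma\in\widehat Z$ lie over a point $x\in X_V\setminus D$ such that $g$ is smooth along the fibre $Y$ through $x$.

The chosen generators of $g_*A_i$ embed $Y$ in $\mathbb P^L$. By (5.1), they give a vector of polynomials
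$$P_i(z)=\Big(\sum_{j\le d}\tau_j^{U,l}(\gamma)z^j\Big)_{0\le l\le L},\qquad P_i(0)\ne0.$$

The variety $Y\subset\mathbb P^L$ is cut out set-theoretically by forms $G$ of degree at most $\deg Y$, and $\deg Y$ does not depend on $x$. Each polynomial $G(P_i(z))$ vanishes to order at least $k+1$ at $0$ and has degree at most $d\deg Y\le k$. So it is zero.

Hence $P_i$ defines a map $f_i:\mathbb P^1\to Y$ whose $k$-jet is the jet underlying $\gamma$, and $A_i\cdot f_i\le d$. Since $A_i$ is $g$-ample, both $\omega\cdot f_i$ and $A_0\cdot f_i$ are at most a fixed multiple of $d$.

Two maps from $\mathbb P^1$ to a projective space coincide if they have the same $k$-jet and the sum of their degrees is at most $k$. This follows by considering $2\times2$ minors. So all the $f_i$ equal a single map $f=f_\gamma$.

The section $df\wedge\vartheta$ in (2.1) vanishes to order at least $k$ at $0$. Curvature decreases in subbundles, so every line subbundle of $f^*E$ has degree at most $C_E\,\omega\cdot f$, for a fixed constant $C_E$. If the section were nonzero, we would get $k+2\le C_E\,\omega\cdot f$. This is excluded by the choice of $C_1$. Thus (2.1) holds.

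**Step 3: for general $\gamma$, the vector $P_i$ has no zero in $\mathbb C$.** On the compact set $\widehat Z\cap\{\|\gamma\|=1\}$, the coefficients of $P_i$ are bounded and $|P_i(0)|$ is bounded below. So there is $\varepsilon\in(0,1)$, possibly depending on $k$, such that
$$|P_i(z)|\ge\varepsilon\quad\text{whenever }|z|\le\varepsilon\text{ and }\|\gamma\|=1.\tag{5.2}$$

The greatest common divisor of the entries of $P_i$ does not depend on the choice of generators. Normalize it to have constant term $1$. On an invariant dense Zariski open subset of $\widehat Z$, it has constant degree $e$, and its leading coefficient $\varphi$ is a nonvanishing holomorphic function of weight $e$.

Up to sign, $\varphi$ is the product of the inverses of the roots. So (5.2) gives $|\varphi|\le\varepsilon^{-e}$ when $\|\gamma\|=1$. If $e>0$, then Lemma 5.1 applied to $\log|\varphi|$ shows that $\xi$ is psef on $Z$, which is false. Hence $e=0$.

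Consequently $P_i$ defines an algebraic trivialization $\hat e_i$ of $f^*A_i$ over $\mathbb C$ that extends $e_i$. An algebraic trivialization over $\mathbb C$ is determined by its value at $0$. Therefore *$f_\gamma$ determines the framed jet $\gamma$*. In particular $f_\gamma$ is nonconstant, since $\gamma$ is not in the zero section.

**Step 4: $f$ is a $\Delta$-line.** Write
$$(\hat e_i\otimes\hat e_0^{-1})(f^*\sigma_i)=\sigma_i(x)\,\hat q_i(z).$$
Then $\hat q_i$ is a polynomial whose divisor is $f^*D_i|_{\mathbb C}$. Its degree is at most $D_i\cdot f\le A_i\cdot f\le d$, and $\hat q_i\equiv q_i\pmod{z^{k+1}}$.

If $m_i=\infty$, then (5.1) gives $\hat q_i=1$. If $m_i<\infty$, then
$$\hat q_i=\Big(1+\sum_{1\le j\le d}c_{i,j}z^j\Big)^{m_i},$$
because both sides have degree at most $m_id\le k$ and they agree modulo $z^{k+1}$. This proves the required divisibility.

**Step 5: the area.** Let $M\subset\widehat Z$ be a smooth invariant dense Zariski open set on which Steps 2–4 apply and $P_0$ has constant degree. Then $\Phi(\gamma,z)=f_\gamma(z)$ is holomorphic on $M\times\mathbb P^1$. By Step 3 it is a family of dimension $n+p(Z)$. Since $f_\gamma(0)=\pi(\gamma)$, these points cover a dense Zariski open subset of $X$.

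Let $a=\omega\cdot f_\gamma>0$, and put
$$\Psi(\gamma)=-\int_{\mathbb P^1}\log|z|\;f_\gamma^*\omega.$$
From $f_{\zeta\gamma}(z)=f_\gamma(\zeta z)$ we get $\Psi(\zeta\gamma)=\Psi(\gamma)+a\log|\zeta|$. The Poincaré–Lelong formula gives
$$dd^c\Psi=\Phi(\cdot,\infty)^*\omega-\Phi(\cdot,0)^*\omega\ \ge\ -\pi^*\omega.$$

Along the fibres of $g$ over $\overline U$, the form $\omega$ is bounded by a multiple of the Fubini–Study form of $\mathbb P^L$. By (5.2), the density of $f_\gamma^*\omega$ is therefore uniformly bounded for $|z|\le\varepsilon$ and $\|\gamma\|=1$. The region $|z|>\varepsilon$ contributes at most $a\log(1/\varepsilon)$ to $\Psi$. So $\Psi$ is bounded above on $\{\|\gamma\|=1\}$.

By Lemma 5.1, the class $\xi+a^{-1}\pi^*\omega$ is psef on $Z$. Hence $a^{-1}>\lambda$. ∎

## 6. Proof of Theorem C

We work under (∗). Let $a_0>0$ be a lower bound for the areas of compact curves in $X$. Fix an integer $p_0\geq1$, and put
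$$\lambda_i=\frac{C_1}k+\begin{cases}1/a_0&i<p_0,\\ 1/i&i\ge p_0.\end{cases}$$

The numbers $\rho$ and $C_1$ do not depend on $k$, and $t>1$. So for large $k$,
$$\sum_{i=1}^{N}\lambda_i\ \le\ \rho C_1+\frac{p_0}{a_0}+H_{\rho k}\ \le\ tH_k.$$

Since $K_V+\Delta_V+t\omega$ is not psef, the conclusion of Lemma 4.1 fails. Hence there are an index $i$ and a dominant $Z$ with $p:=p(Z)\ge i$ such that $\xi+\lambda_i\pi^*\omega$ is not psef on $Z$.

Proposition 5.2 gives a family of $\Delta$-lines tangent to $V$, of dimension $n+p$, with
$$a_0\le\omega\cdot f<1/\lambda_i.$$
This forces $i\ge p_0$. Thus $p\ge p_0$, and $\beta\cdot f\le\omega\cdot f<i\le p$. ∎

## 7. Proofs of Theorem A and Corollary D

*Proof of Theorem A.* Choose a Kähler class $\omega$ such that $\omega-\beta$ is Kähler and $K_V+\omega$ is not psef. Put $s=s(V)$. Let $\Sigma\subset X_V$ be the set of points that lie on a rational curve tangent to $V$ of $\omega$-area at most $s+1$. It suffices to prove that $\Sigma=X_V$.

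The set $\Sigma$ is closed in $X_V$. This follows from Gromov compactness, because equation (2.1) passes to every component of a limit. So we only need to show that $\Sigma$ is dense.

Apply Lemma 2.1 with $\Delta=0$ and the nef class $\omega$, and add a small Kähler class to $\mu^*\omega$. We have $s(V')\le s(V)$, and pushing curves forward does not increase their area. So it suffices to prove density on $X'$. We may thus assume that $V$ is tangent to the fibres of a projective morphism $g$, and that $K_V+t\omega$ is not psef for some $t>1$.

Theorem C, applied with $\Delta=0$ and the class $t\omega$, gives a family $M$ of dimension $n+p$ whose members have area $a<p/t$. Put $m=\lfloor p/(s+1)\rfloor$. Taking $p$ large, we have
$$a/m\le s+1.\tag{7.1}$$

Suppose that the open set $\Omega=X_V\setminus\Sigma$ is nonempty. Choose $f\in M$ such that $x=f(0)$ lies in $\Omega$, the fibre $Y$ of $g$ through $x$ is smooth, and the foliation generated by $V$ is regular near $x$. The set $M_x$ of members sending $0$ to $x$ has dimension at least $p$ at $f$. All its members map into $Y$.

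**Fixing $m$ points.** Let $\Lambda\subset\Omega$ be a local leaf through $x$ of the foliation generated by $V$. It has dimension $s$. Every member of $M_x$ near $f$ maps a fixed small disc about $0$ into $\Lambda$.

Choose distinct points $z_1,\dots,z_m$ in this disc, and put $x_j=f(z_j)\in\Omega$. Evaluation at the $z_j$ maps a neighbourhood of $f$ in $M_x$ to $\Lambda^m$. Its fibre through $f$ has dimension at least $p-sm\ge m$.

Embed $Y$ in $\mathbb P^L$, and let $d$ be the degree of $f$. Consider the maps $\mathbb P^1\to Y$ of degree $d$ that satisfy (2.1) and send each $z_j$ to $x_j$. They form a quasi-projective subset of the projective space of $(L+1)$-tuples of polynomials of degree at most $d$. It has an irreducible component $\mathcal H$ through $f$ with $\dim\mathcal H\ge m$. All members of $\mathcal H$ have area $a$.

**Breaking at all $m$ points.** For $[P]$ in the closure $\overline{\mathcal H}$, the vector $P(z_j)$ is a multiple of a fixed vector representing $x_j$. So $P(z_j)=0$ is a single linear condition on $\overline{\mathcal H}$. Since $\dim\overline{\mathcal H}\ge m$, some $[P]\in\overline{\mathcal H}$ vanishes at all the $z_j$.

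Take $f_\nu=[P_\nu]\in\mathcal H$ with $P_\nu\to P$. After passing to a subsequence, the graphs of the $f_\nu$ converge to a stable map of genus zero into $\mathbb P^1\times Y$. The limit consists of one graph, with trees of rational curves attached in fibres over points of $\mathbb P^1$. Its total $\omega$-area is $a$, and it passes through every point $(z_j,x_j)$.

There is a nonconstant tree over each $z_j$. Otherwise $f_\nu$ would converge uniformly near $z_j$. Choose a linear form $\ell$ with $\ell(x_j)\ne0$ and $\ell(P)\not\equiv0$. Then, for large $\nu$, the polynomial $\ell(P_\nu)$ would have no zero in a fixed neighbourhood of $z_j$. This contradicts Hurwitz's theorem, because $\ell(P)(z_j)=0$.

The fibre of the limit over $z_j$ is connected, so it contains a rational curve $R_j$ through $x_j$. This curve satisfies (2.1), and hence it is tangent to $V$. Since $\sum_j\omega\cdot R_j\le a$, inequality (7.1) gives $\omega\cdot R_j\le s+1$ for some $j$. Then $x_j\in\Sigma$, which contradicts $x_j\in\Omega$. ∎

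*Proof of Corollary D.* Suppose that a torsion-free quotient of $(V^*)^{\otimes m}$ has a determinant that is not psef. Then this quotient has negative degree for some movable class $\alpha$. By (F1), $\mu_{\alpha,\max}(V)>0$.

The maximal destabilizing subsheaf $W\subset V$ is therefore a distribution with $K_W$ not psef. Apply Theorem A to $W$, with $\beta$ a small Kähler class. It gives rational curves of bounded area, tangent to $V$, through all points of $X_W\cap X_V$. By Gromov compactness, such curves pass through all points of $X_V$. This contradicts the hypothesis. ∎

## 8. Proof of Theorem B

**Lemma 8.1.** *Suppose that $D$ has simple normal crossings. Then every dominating family of $\Delta$-lines of dimension $n+p$ satisfies*
$$-(K_X+\Delta)\cdot f\ge\max(p,1).$$

*Proof.* Take a general $u\in M$ and put $f=f_u$. We may assume that:

* $f(0)\notin D$, and evaluation at $0$ is a submersion at $u$;
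* the map $T_uM\to H^0(f^*T_X)$ is injective;
* over a neighbourhood of $u$, the set $\Phi^{-1}(D)\cup(M\times\{\infty\})$ is a disjoint union of sections.

Define a subsheaf $\mathcal E\subset f^*T_X$ of rank $n$ as follows. Near $(u,z)$ with $z\in\mathbb C$, the divisibility conditions allow us to lift $\Phi$ to a $y$-chart of Section 3. Near such a point $z$, let $\mathcal E$ be the pullback of the tangent bundle of that chart. Near $\infty$, let $\mathcal E=f^*T_X(-\log D)$. These sheaves agree with $f^*T_X$ away from $f^{-1}(D)$, so they glue.

The colength of $\mathcal E$ at $z\in\mathbb C$ is $\operatorname{ord}_zf^*\Delta$. At $\infty$ it is $\operatorname{ord}_\infty f^*D\ge\operatorname{ord}_\infty f^*\Delta$. Hence
$$\deg\mathcal E\le-(K_X+\Delta)\cdot f.$$

The derivatives of $\Phi$ along $M$ are sections of $\mathcal E$. At finite points this follows from the lifting. At $\infty$ it follows because the contact orders are locally constant in $u$.

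These sections generate $\mathcal E$ at $0$, so $\mathcal E$ is a sum of line bundles of nonnegative degree. Therefore
$$n+p\le h^0(\mathcal E)=n+\deg\mathcal E.$$
Finally, $df(z\partial_z)$ is a nonzero section of $\mathcal E$ that vanishes at $0$. So $\deg\mathcal E\ge1$. ∎

*Proof of Theorem B, part 2.* Suppose that $K_X+\Delta+\beta$ is not psef. Apply Theorem C with $V=T_X$, for which $\Delta_V=\Delta$. Together with Lemma 8.1, it gives a dominating family with
$$\beta\cdot f<p\le-(K_X+\Delta)\cdot f.$$

Conversely, a psef class has nonnegative degree on any dominating family. Indeed, some member is not contained in the polar set of a positive current in that class, and the current can be pulled back to that member.

*Part 1.* If $K_X+\Delta$ is not psef, then Theorem C gives $\Delta$-lines through all points of a dense Zariski open set.

Conversely, suppose that a $\Delta$-line passes through a general point $x$. After reparametrizing, we may assume $f(0)=x\notin D$. Stratifying by contact orders, the $\Delta$-lines with $f(0)\notin D$ form a countable union of connected locally closed submanifolds of $\operatorname{Mor}(\mathbb P^1,X)$. By Sard's theorem, one of these is a dominating family. Lemma 8.1 gives $(K_X+\Delta)\cdot f\le-1$ on this family, so $K_X+\Delta$ is not psef. ∎
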